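\documentclass{amsart}
\usepackage{amssymb}
\usepackage[colorlinks=true, linkcolor=blue, citecolor=blue, urlcolor=blue]{hyperref}

\numberwithin{equation}{section}
\newtheorem{thm}[equation]{Theorem}
\newtheorem{lem}[equation]{Lemma}
\newtheorem{cor}[equation]{Corollary}
\newtheorem{prop}[equation]{Proposition}
\newtheorem*{ques*}{Question}
\theoremstyle{definition}
\newtheorem{defn}[equation]{Definition}
\newtheorem{eg}[equation]{Example}
\theoremstyle{remark}
\newtheorem{rmk}[equation]{Remark}

\DeclareMathOperator{\Spin}{Spin}
\DeclareMathOperator{\SO}{SO}
\DeclareMathOperator{\Sp}{Sp}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\PGL}{PGL}
\DeclareMathOperator{\SB}{SB}
\DeclareMathOperator{\Br}{Br}
\DeclareMathOperator{\CH}{CH}
\DeclareMathOperator{\Ch}{Ch}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\car}{char}
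\DeclareMathOperator{\disc}{disc}
\DeclareMathOperator{\ev}{ev}
\newcommand{\Aff}{\mathbb{A}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\Gm}{\mathbb{G}_m}
\newcommand{\Ga}{\mathbb{G}_a}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\ot}{\otimes}
\newcommand{\qform}[1]{\langle #1 \rangle}

\begin{document}

\title{Noether's problem for spin groups, one prime at a time}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $V$ be a generically free representation of the split group $\Spin_n$ over a field $k$. We prove that $V/\Spin_n$ is $p$-retract rational for every $n$ and every prime $p$, and that it is stably rational if $k$ has characteristic 2. In particular, over $\C$ it has no unramified cohomology in any positive degree. We also show that the cohomological invariants of $\Spin_n$ over $\C$ are detected on finite abelian subgroups, and we give an exponential upper bound for 3-Pfister numbers up to extensions of odd degree. The main tool is a chain lemma for split tensor products of any number of symbol algebras of prime degree.
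\end{abstract}

\maketitle

\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

This paper concerns the quotient $V/G$ of a representation $V$ of a simple algebraic group $G$ when the generic stabilizer is trivial, i.e., when $V$ is \emph{generically free}. That is the typical case: Garibaldi and Guralnick \cite[Th.~4.1]{GG}, building on work of Guralnick and Lawther, list all the faithful irreducible exceptions.

The stable birational type of such a quotient depends only on $G$, and \emph{Noether's problem} asks whether it is that of a point, see \cite{CS}. Among the split simply connected groups of classical type, the problem is open only for $\Spin_n$. The answer is yes for $n \le 14$ in characteristic $\ne 2$, see \cite{RS} and the earlier work cited there. The proofs use the stabilizer of a generic spinor, and for $n > 16$ that stabilizer is just the kernel of the representation \cite{GG:spin}. For general $n$, the unramified cohomology of $\C(V)^{\Spin_n}$ is known to vanish in degree 2 \cite{Bo} and degree 3 \cite{Me:unr}, see also \cite{Baek}. Merkurjev has conjectured that $V/\Spin_n$ is not even retract rational for large $n$ \cite{Me:inv}.

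He also introduced a version of retract rationality for each prime $p$ \cite{Me:versal}. A variety $X$ is \emph{$p$-retract rational} if there is a dominant rational map to $X$ from a rational variety such that the closed points of degree prime to $p$ are dense in the generic fiber. For $X = V/G$ this says that $G$-torsors can be described by independent parameters, after a field extension of degree prime to $p$. Our main result, proved in \S\ref{spin.sec}, is:

\begin{thm} \label{main}
Let $V$ be a generically free representation of the split group $\Spin_n$ over a field $k$, where $n \ge 3$. Then $V/\Spin_n$ is $p$-retract rational for every prime $p$.
\end{thm}

The content of the theorem is the case $p = 2$. It removes the restriction on the degree from the vanishing results above.

\begin{cor} \label{CH0}
Suppose $\car k = 0$, and let $\bar{X}$ be a smooth projective variety birational to $V/\Spin_n$. The degree map $\CH_0(\bar{X}_F) \to \Z$ is an isomorphism for every field $F \supseteq k$. Consequently $H^d_{\mathrm{nr}}(k(\bar{X})/k, \mu_\ell^{\ot j}) = H^d(k, \mu_\ell^{\ot j})$ for all $d$, $j$, and $\ell$.
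\end{cor}

When $\car k \ne 2$ we do not prove retract rationality itself, because our argument needs an extension of odd degree. So Merkurjev's conjecture remains open there, but neither unramified cohomology nor zero-cycles can establish it.

\subsection*{Characteristic 2} Here no extension is needed, and Noether's problem has a positive answer. The following is proved in \S\ref{two.sec}.

\begin{thm} \label{char2}
If $\car k = 2$, then $V/\Spin_n$ is stably rational for every $n \ge 3$ and every generically free representation $V$.
\end{thm}

\subsection*{A chain lemma} Let $F$ be a field containing a primitive $p$th root of unity, and write $(a,b)$ for the symbol algebra of degree $p$. Consider a list $a_1, b_1, \ldots, a_m, b_m$ of elements of $F^\times/F^{\times p}$. Choose integers $r_i$, $s_i$, put
\begin{equation} \label{alpha}
\alpha := \prod\nolimits_i (-1)^{r_i s_i} a_i^{-s_i} b_i^{r_i},
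\end{equation}
and choose a nonzero norm $\nu$ from $F[T]/(T^p - \alpha)$. Replacing each $a_i$ by $a_i \nu^{r_i}$ and each $b_i$ by $b_i \nu^{s_i}$ is called a \emph{move}. It does not change the algebra $\bigotimes_i (a_i, b_i)$. Theorem \ref{main} rests on the following result, proved in \S\S\ref{frames.sec}--\ref{chain.sec}.

\begin{thm} \label{chain}
If $(a_1,b_1) \ot \cdots \ot (a_m,b_m)$ is split, then over some finite extension of $F$ of degree prime to $p$, at most $3p^m$ moves transform $a_1, b_1, \ldots, a_m, b_m$ into $1, \ldots, 1$.
\end{thm}

\subsection*{Cohomological invariants} The invariants of $\Spin_n$ have been determined only for small $n$, see \cite{Ga}. In \S\ref{inv.sec} we prove a splitting principle that holds for all $n$.

\begin{thm} \label{detect}
Let $k$ be algebraically closed of characteristic $\ne 2$. A cohomological invariant of $\Spin_n$ with coefficients in $\Z/2$ that restricts to zero on every finite abelian $2$-subgroup is zero. Every such invariant of degree greater than $\lfloor n/2 \rfloor + 1$ is zero.
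\end{thm}

In the second sentence, ``such'' refers only to the coefficients. The bound is linear in $n$, whereas the essential dimension of $\Spin_n$ grows exponentially \cite{BRV}.

\subsection*{Pfister numbers} A quadratic form of even dimension $n$ with trivial discriminant and Clifford invariant is Witt equivalent to a sum of forms similar to 3-fold Pfister forms, by a theorem of Merkurjev. Brosnan, Reichstein, and Vistoli \cite{BRV} proved that the number of summands needed grows at least exponentially in $n$. We know of no earlier explicit upper bound for large $n$. We prove in \S\ref{pfister.sec}:

\begin{thm} \label{pfister}
Let $q$ be a quadratic form of even dimension $n$ with trivial discriminant and Clifford invariant, over a field of characteristic $\ne 2$. Over some extension of odd degree, $q$ is Witt equivalent to a sum of at most $n 2^{n/2}$ forms similar to $3$-fold Pfister forms.
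\end{thm}

\subsection*{Other results} Theorem \ref{main} and the splitting principle also hold for extraspecial $p$-groups (Theorem \ref{finite}). Our proof of Theorem \ref{chain} uses no $K$-theory, and it yields a short new proof of injectivity in the Merkurjev--Suslin theorem (\S\ref{MS.sec}).

\subsection*{Sources of the method} The idea of finding chains of symbols over prime-to-$p$ extensions by computing a degree on a tower of projective bundles is due to Rost, whose chain lemma treats a single symbol, see \cite{HW}. The link between such towers and divided differences goes back to Bott--Samelson and Demazure \cite{De}, and the ideal $I$ in \S\ref{tower.sec} is a version of the ideal of generalized invariants of Kac and Peterson \cite{KP}. The new points are to run the tower over moves that mix all the symbols, so that the group $\Sp_{2m}(\F_p)$ appears, and the nonvanishing statement in Proposition \ref{nonzero}.

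\section{Notation and background} \label{back.sec}

Throughout, $k$ is a field, $p$ is a prime, and all fields and local rings under discussion are $k$-algebras. A \emph{prime-to-$p$ extension} is a finite field extension whose degree is not divisible by $p$. Quadratic forms are nondegenerate, and $\disc$ denotes the signed discriminant. For a smooth variety $Y$ we put $\Ch(Y) := \CH^*(Y)/p$.

Let $G$ be a smooth affine algebraic group over $k$. A generically free representation $V$ of $G$ has a dense open subset $U$ that is a $G$-torsor over a variety $X$. We write $V/G$ for $X$; only its function field $k(V)^G$ matters.

\subsection*{Lifting torsors} Let $E$ be a field. Call $\xi \in H^1(E,G)$ \emph{liftable} if it lies in the image of $H^1(R,G)$ for every regular local ring $R$ with residue field $E$. We say that $G$ has the \emph{$p$-lifting property} if every $G$-torsor over a field becomes liftable over some prime-to-$p$ extension. The next lemma is Saltman's criterion \cite{Sa} in the $p$-local setting of \cite{Me:versal}.

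\begin{lem} \label{lift.retract}
If $G$ has the $p$-lifting property, then $V/G$ is $p$-retract rational.
\end{lem}

\begin{proof}
Put $K := k(X)$ and let $\xi$ be the generic fiber of $U \to X$. Pick a prime-to-$p$ extension $E/K$ such that $\xi_E$ is liftable. Since $E$ is finitely generated over $k$, it is the residue field of a point $s$ of some affine space over $k$. Lifting $\xi_E$ to the local ring at $s$ and spreading out, we obtain a $G$-torsor $T$ over an open neighborhood of $s$ with $T_s \cong \xi_E$.

The variety $Y := (T \times U)/G$ is open in the vector bundle $(T \times V)/G$ over that neighborhood, so it is rational. The projection $Y \to X$ is smooth because $T$ is smooth over $k$. The isomorphism $T_s \cong \xi_E$ gives an $E$-point of the generic fiber $Y_K$, so $Y_K$ has a closed point $y$ of degree prime to $p$.

Let $Y_0$ be a dense open subset of $Y_K$ not containing $y$. As $Y_K$ is smooth, it contains an integral curve that passes through $y$, is regular there, and meets $Y_0$. On the regular projective model of this curve, weak approximation shows that $y$ is linearly equivalent to a divisor supported over $Y_0$. Some point of that divisor has degree prime to $p$, and so does its image in $Y_0$.
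\end{proof}

\begin{lem} \label{central}
Suppose $\car k \ne p$, and let $1 \to \mu_p \to G \to \bar{G} \to 1$ be a central extension. Let $R$ be a regular local ring with residue field $E$ and fraction field $K$, and let $\xi \in H^1(E,G)$. Suppose the image of $\xi$ in $H^1(E,\bar{G})$ lifts to a class $\bar\eta \in H^1(R,\bar{G})$ whose coboundary vanishes in $H^2(K,\mu_p)$. Then $\xi$ lifts to $H^1(R,G)$.
\end{lem}

\begin{proof}
Because $R$ is regular and local, $H^2(R,\mu_p)$ injects into $\Br(K)$. So $\bar\eta$ is the image of some $\eta \in H^1(R,G)$. The classes $\eta_E$ and $\xi$ have the same image in $H^1(E,\bar{G})$, so they differ by the action of an element of $H^1(E,\mu_p) = E^\times/E^{\times p}$ \cite[I.5.7]{Se}. Lift that element to $R^\times$ and let it act on $\eta$.
\end{proof}

\section{Frames and moves} \label{frames.sec}

In \S\S\ref{frames.sec}--\ref{chain.sec} we assume that $k$ contains a primitive $p$th root of unity $\zeta$. The algebra $(a,b)$ has generators $x$, $y$ with $x^p = a$, $y^p = b$, and $xy = \zeta yx$.

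Fix $m \ge 1$ and put $N := p^m$. Let $W$ be a $2m$-dimensional vector space over $\F_p$ with a nondegenerate alternating form, and fix a symplectic basis $e_1, f_1, \ldots, e_m, f_m$, with $\qform{e_i, f_i} = 1$. For nonzero $v \in W$ put
\[
\tau_v(w) := w + \qform{w,v} v.
\]
The transvections of $W$ are the powers of the $\tau_v$, and they generate $\Sp(W)$.

\begin{defn}
Let $R$ be a local ring and $D$ an Azumaya $R$-algebra of degree $N$. A \emph{frame} of $D$ is a family $(x_w)_{w \in W}$ of units of $D$ such that
\[
x_w x_{w'} \in R^\times x_{w+w'} \quad \text{and} \quad x_w x_{w'} = \zeta^{\qform{w,w'}} x_{w'} x_w \quad \text{for all $w, w' \in W$.}
\]
We identify frames that differ by multiplying each $x_w$ by an element of $R^\times$.
\end{defn}

The elements $x_0$ and $x_w^p$ lie in $R^\times$. We call $a_i := x_{e_i}^p$ and $b_i := x_{f_i}^p$, taken modulo $p$th powers, the \emph{slots} of the frame. If $R$ is a field, the $x_{e_i}$ and $x_{f_i}$ define a homomorphism $\bigotimes_i (a_i,b_i) \to D$, which is an isomorphism because its source is simple of dimension $N^2$. In particular the $x_w$ are a basis of $D$. Conversely, the monomials in the standard generators of $\bigotimes_i (a_i,b_i)$ are a frame with slots $a_i$, $b_i$.

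\subsection*{Moves} Take a frame and a nonzero $v \in W$. The algebra $L := R[T]/(T^p - x_v^p)$ has an automorphism $\sigma$ with $\sigma(T) = \zeta T$. Map $L$ to $D$ by $T \mapsto x_v$, and denote elements of $L$ and their images by the same letter. Then $x_w u = \sigma^{\qform{w,v}}(u) x_w$ for $u \in L$. For an integer $c \ge 0$ put
\[
u_c := u \, \sigma(u) \cdots \sigma^{c-1}(u).
\]
Thus $\nu := u_p \in R$ is the norm of $u$, and $u_{c+p} = \nu u_c$. Now suppose $u$ is a unit, and define
\begin{equation} \label{move}
x'_w := u_c \, x_w, \quad \text{where $0 \le c < p$ and $c \equiv \qform{w,v} \bmod p$.}
\end{equation}
If $c'$ corresponds to $w'$, then $x'_w x'_{w'} = u_{c+c'} x_w x_{w'}$. It follows that $(x'_w)$ is again a frame, and that
\begin{equation} \label{power}
(x'_w)^p = \nu^c x_w^p.
\end{equation}
We say it is obtained by the \emph{move} $(v,u)$.

\begin{lem} \label{move.facts}
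Moves have the following properties.
\begin{enumerate}
\item \label{mf.inv} The move $(v,u)$ is undone by the move $(v,u^{-1})$.
\item \label{mf.trans} For each transvection $\tau$, some move replaces $(x_w)$ by $(x_{\tau(w)})$.
\item \label{mf.lift} Every move on the reduction of a frame to the residue field of $R$ is the reduction of a move over $R$.
\item \label{mf.slots} Over a field, a move on a frame changes its slots by a move in the sense of the introduction.
\end{enumerate}
\end{lem}

\begin{proof}
For \eqref{mf.inv}, note that $x'_v = x_v$. For \eqref{mf.trans} with $\tau = \tau_v^j$, take $u = x_v^j$. For \eqref{mf.lift}, an element of $L$ whose reduction is a unit is itself a unit.

For \eqref{mf.slots}, put $r_i := \qform{e_i,v}$ and $s_i := \qform{f_i,v}$, so that $v = \sum (r_i f_i - s_i e_i)$. Then $x_v$ is a scalar multiple of $\prod x_{e_i}^{-s_i} x_{f_i}^{r_i}$, so $x_v^p$ agrees modulo $p$th powers with the element $\alpha$ of \eqref{alpha}. (For odd $p$ the sign in \eqref{alpha} is a $p$th power.) Now apply \eqref{power}.
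\end{proof}

\section{Towers of moves} \label{tower.sec}

Fix a central simple algebra $D$ of degree $N$ over a field $F$ and a frame of $D$. To each finite sequence of nonzero vectors in $W$ we attach a smooth projective $F$-variety $Y$, which we call a \emph{tower}. Its \emph{length} is the length of the sequence. It carries line bundles $\cL_w$ and maps
\[
x_w \colon \cL_w \to D \ot \cO_Y \qquad (w \in W).
\]

For the empty sequence, $Y = \Spec F$ and $\cL_w$ is the line spanned by the element $x_w$ of the given frame. Suppose $Y$ has been constructed, and append a vector $v$ to the sequence. The new tower is the bundle of lines
\[
Y' := \PP(\cO_Y \oplus \cL_v \oplus \cdots \oplus \cL_v^{\ot (p-1)}) \xrightarrow{\ \pi\ } Y.
\]
For $0 \le j < p$, let $u^{(j)} \colon \cO(-1) \to D \ot \cO_{Y'}$ be the restriction to the tautological line of the map that is $\zeta^{ij} x_v^i$ on the summand $\cL_v^{\ot i}$. With $c$ as in \eqref{move}, put
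\[
\cL'_w := \cO(-c) \ot \pi^* \cL_w \quad \text{and} \quad x'_w := u^{(0)} u^{(1)} \cdots u^{(c-1)} x_w.
\]

For a field $E \supseteq F$, a point of $Y(E)$ determines elements $x_w \in D_E$, each up to a factor in $E^\times$. They need not be units.

\begin{lem} \label{boundary}
Let $Y$ be a tower of length $\ell$. Suppose that at some point of $Y(E)$ one of the $x_w$ is not a unit. Then at most $\ell - 1$ moves over $E$ transform the given frame into one in which $x_v^p \in E^{\times p}$ for some $v \ne 0$.
\end{lem}

\begin{proof}
Follow the images of the point up the tower, starting from $\Spec F$. Suppose that at some stage the $x_w$ are a frame, and that the next vector is $v$. The point at the next stage is given by an element $u$ of $E[T]/(T^p - x_v^p)$, which is nonzero and is defined up to scalars, and $u^{(j)} = \sigma^j(u)$ there. If $u$ is a unit, then the $x'_w$ are the frame \eqref{move}. By hypothesis this cannot happen at every stage. At the first stage where it fails, $E[T]/(T^p - x_v^p)$ has a nonzero element that is not a unit. So $T^p - x_v^p$ is reducible, i.e., $x_v^p \in E^{\times p}$.
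\end{proof}

\subsection*{Chow rings} Put $y_w := c_1(\cL_w^{-1}) \in \Ch(Y)$, and put $h := c_1(\cO(1)) \in \Ch(Y')$. By the projective bundle formula, $\Ch(Y')$ is free over $\Ch(Y)$ with basis $1, h, \ldots, h^{p-1}$, and $\prod_{i=0}^{p-1} (h - i y_v) = 0$. Thus
\begin{equation} \label{chow}
h^p = y_v^{p-1} h \quad \text{and} \quad y'_w = y_w + \qform{w,v} h.
\end{equation}

\begin{lem} \label{duality}
Let $Y$ be a tower and $\gamma \in \Ch(Y)$ a nonzero homogeneous element. There is a product $\beta$ of first Chern classes of line bundles such that $\beta\gamma$ is a class of zero-cycles whose degree is nonzero modulo $p$.
\end{lem}

\begin{proof}
This is clear in length 0. For a class $\gamma = \sum_{i<p} \gamma_i h^i$ on $Y'$, let $i$ be the largest index with $\gamma_i \ne 0$. Then $\pi_*(h^{p-1-i} \gamma) = \gamma_i$, and we finish by induction and the projection formula.
\end{proof}

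By \eqref{chow} and induction, $y_w$ is an $\F_p$-linear function of $w$. So, writing $S$ for the symmetric algebra of $W$ over $\F_p$, each tower gives a homomorphism of graded rings
\[
\rho_Y \colon S \to \Ch(Y), \qquad w \mapsto y_w.
\]
Let $I \subset S$ be the intersection of the kernels of $\rho_Y$ over all towers $Y$. It is a homogeneous ideal with $I_0 = 0$. Write $S_+$ for the ideal generated by $W$.

\begin{lem} \label{ideal}
\begin{enumerate}
\item \label{ideal.inv} For $f \in I$ and $g \in \Sp(W)$, we have $gf - f \in S_+ I$.
\item \label{ideal.len} If $f \in S_d$ is not in $I$, then $\rho_Y(f) \ne 0$ for some tower $Y$ of length at most $d$.
\end{enumerate}
\end{lem}

\begin{proof}
Fix a nonzero $v \in W$ and consider the ring homomorphism
\[
S \to S[h]/(h^p - v^{p-1} h), \qquad w \mapsto w + \qform{w,v} h,
\]
where $h$ is for the moment an indeterminate. Write the image of $f \in S_d$ as $\sum_{i<p} f^{(i)} h^i$ with $f^{(i)} \in S_{d-i}$. Setting $h = 0$ and $h = v$ gives
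\begin{equation} \label{specialize}
f^{(0)} = f \quad \text{and} \quad \tau_v f = \sum\nolimits_{i<p} f^{(i)} v^i.
\end{equation}
If $Y'$ is obtained from a tower $Y$ by appending $v$, then \eqref{chow} gives
\begin{equation} \label{expand}
\rho_{Y'}(f) = \sum\nolimits_{i<p} \rho_Y(f^{(i)}) h^i,
\end{equation}
and this is zero if and only if every $\rho_Y(f^{(i)})$ is zero.

\eqref{ideal.inv}: Let $f \in I_d$. As $Y$ in \eqref{expand} is arbitrary, every $f^{(i)}$ lies in $I$. By \eqref{specialize}, $\tau_v f - f \in S_+ I$. So each $\tau_v$ preserves $I$ and acts trivially on $I/S_+ I$, and the same holds for the group they generate.

\eqref{ideal.len}: Use induction on $d$, the case $d = 0$ being clear. For $d > 0$, take a shortest tower $Y'$ with $\rho_{Y'}(f) \ne 0$. It is obtained by appending some $v$ to a tower $Y$, and $\rho_Y(f) = 0$. By \eqref{expand}, $f^{(i)} \notin I$ for some $i \ge 1$. By induction $f^{(i)}$ is nonzero on a tower of length at most $d - 1$. Append $v$ to that tower and apply \eqref{expand} again.
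\end{proof}

Here is the central computation of the paper.

\begin{prop} \label{nonzero}
For every nonzero $w \in W$, there is a tower $Y$ of length at most $N$ such that $y_w^N \ne 0$ in $\Ch(Y)$.
\end{prop}

\begin{proof}
Let $\F$ be the field with $N^2$ elements, and pick a nonzero $\delta \in \F$ with $\delta + \delta^N = 0$. The $\F_p$-bilinear form
\[
(s,t) \mapsto \Tr_{\F/\F_p}(\delta s t^N)
\]
on $\F$ is nondegenerate. It is alternating, because the trace of $\delta s^{N+1}$ to $\F_N$ is $(\delta + \delta^N)s^{N+1} = 0$. So we may identify $W$ with $\F$ equipped with this form. Pick $\lambda \in \F^\times$ of order $N+1$. Multiplication by $\lambda$ preserves the form, so it is an element $g$ of $\Sp(W)$.

The identity map $W \to \F$ extends to a ring homomorphism $\ev \colon S \to \F$, and $\ev(gf) = \lambda^d \ev(f)$ for $f \in S_d$. We claim that
\[
\ev(I_d) = 0 \quad \text{for $0 \le d \le N$.}
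\]
This holds for $d = 0$. Let $1 \le d \le N$ and $f \in I_d$. By Lemma \ref{ideal}\eqref{ideal.inv}, $gf - f$ lies in the ideal generated by the elements of $I$ of degree less than $d$. By induction, $(\lambda^d - 1)\ev(f) = 0$. Since $\lambda^d \ne 1$, the claim follows.

On the other hand, $\ev(w^N) = \ev(w)^N \ne 0$. So $w^N \notin I$, and Lemma \ref{ideal}\eqref{ideal.len} applies.
\end{proof}

\begin{eg}
Take $p = 2$, $m = 1$, and the sequence $e_1, f_1$, with hyperplane classes $h_1$, $h_2$. After the first step $h_1^2 = 0$, $y_{e_1} = 0$, and $y_{f_1} = h_1$. After the second, $y_{e_1} = h_2$ and $y_{e_1}^2 = h_1 h_2$, which is the class of a point.
\end{eg}

\section{The chain lemma: Proof of Theorem \ref{chain}} \label{chain.sec}

The exponent $N$ in Proposition \ref{nonzero} is exactly the dimension of a simple module over a split algebra of degree $N$. We now use this.

\begin{prop} \label{onestep}
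Given a frame of $M_N(F)$, there is a prime-to-$p$ extension $E/F$ such that at most $N-1$ moves over $E$ transform it into a frame with $x_v^p \in E^{\times p}$ for some $v \ne 0$.
\end{prop}

\begin{proof}
Pick a nonzero $w \in W$, a tower $Y$ as in Proposition \ref{nonzero}, and a nonzero $\psi \in F^N$. Then $x_w \psi$ is a section of the rank $N$ bundle $\cL_w^{-1} \ot F^N$, whose top Chern class modulo $p$ is $y_w^N$. Let $Z$ be its zero scheme. The top Chern class is the pushforward of a cycle class on $Z$ \cite[Prop.~14.1]{Fu}, and so is its product with any first Chern classes of line bundles. By Lemma \ref{duality}, $Z$ supports a zero-cycle of degree prime to $p$. Hence $Z$ has a point over a prime-to-$p$ extension $E$. At that point $x_w \psi = 0$, so $x_w$ is not a unit. Apply Lemma \ref{boundary}.
\end{proof}

In view of Lemma \ref{move.facts}\eqref{mf.slots}, the next statement implies Theorem \ref{chain}.

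\begin{thm} \label{chain.frame}
Given a frame of $M_N(F)$, there is a prime-to-$p$ extension $E/F$ such that at most $3N$ moves over $E$ transform it into a frame all of whose slots are $1$.
\end{thm}

\begin{proof}
Start with the moves of Proposition \ref{onestep}. Every nonzero vector of $W$ is the image of $e_1$ under a product of at most two transvections. So after at most two further moves we have $a_1 = 1$, by Lemma \ref{move.facts}\eqref{mf.trans}. Now every $\nu \in E^\times$ is a norm from $E[T]/(T^p - 1)$. A move with $v = e_1$ multiplies $b_1$ by $\nu^{-1}$ and fixes the other slots, so one more move gives $a_1 = b_1 = 1$.

If $m > 1$, let $W'$ be the span of the $e_i$, $f_i$ with $i \ge 2$. The $x_w$ with $w \in W'$ are a frame of $\bigotimes_{i \ge 2} (a_i,b_i)$, and this algebra is split because $(a_1,b_1)$ is. A move $(v,u)$ on the smaller frame is also a move on the whole frame, and it fixes $x_{e_1}$ and $x_{f_1}$. We finish by induction on $m$. The total number of moves is at most $\sum_{j=1}^m (p^j + 2) \le 3p^m$.
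\end{proof}

\begin{cor} \label{frame.lift}
With $E$ as in Theorem \ref{chain.frame}, let $R$ be a local ring with residue field $E$. The given frame, viewed in $M_N(E)$, is the reduction of a frame of $M_N(R)$.
\end{cor}

\begin{proof}
The algebra $(1,1)^{\ot m}$ is split over $k$, so $M_N(k)$ has a frame whose slots are all 1. By the Skolem--Noether theorem, any frame of $M_N(E)$ with these slots is conjugate to that one. It therefore lifts to $R$, since $\GL_N(R) \to \GL_N(E)$ is onto. Now undo the moves one at a time, using Lemma \ref{move.facts}\eqref{mf.inv} and \eqref{mf.lift}.
\end{proof}

\section{Spin groups: Proof of Theorem \ref{main}} \label{spin.sec}

A stably rational variety is $p$-retract rational for all $p$, so in characteristic 2 Theorem \ref{main} follows from Theorem \ref{char2}. In this section we assume $\car k \ne 2$. Let $q_0$ be the split form of dimension $n$ that defines $\SO_n$ and $\Spin_n$, and put
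\[
m := \lfloor (n-1)/2 \rfloor, \qquad N := 2^m.
\]

We use the following standard facts, see \cite[\S\S29, 31]{KMRT} and \cite[Ch.~V]{Lam}. For a field $F$, the set $H^1(F,\SO_n)$ classifies forms $q = \qform{t_1, \ldots, t_n}$ with the same determinant as $q_0$. The coboundary for $1 \to \mu_2 \to \Spin_n \to \SO_n \to 1$ sends $q$ to its Clifford invariant. This is the Brauer class of the even Clifford algebra $C_0(q')$, where $q' := \qform{t_1, \ldots, t_{2m+1}}$.

\begin{eg}[Clifford frames] \label{clifford}
Let $W$ be the group of subsets of even size of $\{1, \ldots, 2m+1\}$ under symmetric difference, with the nondegenerate alternating form $\qform{J,J'} := |J \cap J'| \bmod 2$. The Clifford algebra of $q'$ has anticommuting generators $\varepsilon_j$ with $\varepsilon_j^2 = t_j$. The products $x_J := \prod_{j \in J} \varepsilon_j$ for $J \in W$ are a frame of $C_0(q')$, for $p = 2$ and $\zeta = -1$. We have $x_J^2 = \disc q_J$, where $q_J$ is the diagonal form with entries $t_j$, $j \in J$.
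\end{eg}

\begin{proof}[Proof of Theorem \ref{main}]
By Lemma \ref{lift.retract}, it suffices to verify the $p$-lifting property. Let $\xi \in H^1(F,\Spin_n)$, with associated form $q = \qform{t_1, \ldots, t_n}$.

After adjoining square roots, $q$ becomes isometric to $q_0$. Then $\xi$ comes from $H^1(-,\mu_2)$, and one more square root makes it trivial. The trivial torsor is liftable, which settles the case of odd $p$.

Let $p = 2$. The Clifford invariant of $q$ is trivial, so Example \ref{clifford} gives a frame of $C_0(q') \cong M_N(F)$. Take $E/F$ of odd degree as in Corollary \ref{frame.lift}, and let $R$ be a regular local ring with residue field $E$ and fraction field $K$. Lifting the frame and rescaling, we obtain anticommuting elements $z_1, \ldots, z_{2m} \in M_N(R)$ such that $z_j$ reduces to $\varepsilon_j \varepsilon_{2m+1}$ and $z_j^2 \in R^\times$. Choose a lift $\tilde{t}_{2m+1} \in R^\times$ of $t_{2m+1}$, and put
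\[
\tilde{t}_j := -z_j^2/\tilde{t}_{2m+1} \quad (j \le 2m), \qquad \tilde{q}' := \qform{\tilde{t}_1, \ldots, \tilde{t}_{2m+1}}.
\]
Then $\tilde{q}'$ reduces to $q'_E$. The $z_j$ satisfy the defining relations of $C_0(\tilde{q}'_K)$, a simple algebra of dimension $N^2$, so $C_0(\tilde{q}'_K) \cong M_N(K)$.

Put $d := \det(q_0) \det(\tilde{q}')$. Define $\tilde{q} := d \tilde{q}'$ if $n$ is odd, and $\tilde{q} := \tilde{q}' \perp \qform{d}$ if $n$ is even. In both cases $\tilde{q}$ has the same determinant as $q_0$ modulo squares in $R^\times$, so it comes from a class in $H^1(R,\SO_n)$, and its reduction is isometric to $q_E$. Scaling a form does not change its even Clifford algebra, so $\tilde{q}_K$ has trivial Clifford invariant. By Lemma \ref{central}, $\xi_E$ lifts to $R$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{CH0}]
Put $K := k(\bar{X})$ and let $\eta \in \bar{X}(K)$ be the generic point. Fix a prime $p$. By Theorem \ref{main}, there are an open subset $Y$ of an affine space over $k$, a morphism $Y \to \bar{X}$, and a prime-to-$p$ extension $E/K$ such that $\eta_E$ is the image of a point of $Y(E)$. Join this point to a point of $Y(k)$ by a line. As $\bar{X}$ is proper, we find that $\eta_E$ is rationally equivalent on $\bar{X}_E$ to a point defined over $k$. Pushing forward to $\bar{X}_K$ shows that $[E:K]\,\eta$ lies in the image of $\CH_0(\bar{X}) \to \CH_0(\bar{X}_K)$.

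Since $p$ was arbitrary, $\eta$ itself lies in this image. For a smooth projective variety, that is equivalent to the first assertion \cite[Lemma 1.3]{ACP}. The first assertion implies that the unramified elements of every cycle module are constant \cite[Th.~2.11]{Me:cycle}, which gives the second.
\end{proof}

\section{Characteristic 2: Proof of Theorem \ref{char2}} \label{two.sec}

In this section $\car k = 2$, and $m$ and $N$ are as in \S\ref{spin.sec}. Write $[a,b)$ for the quaternion algebra with generators $z$, $x$ such that $z^2 + z = a$, $x^2 = b$, and $zx + xz = x$. The following calculation is in the spirit of Hochschild's description of algebras with a purely inseparable splitting field \cite{Ho}.

\begin{lem} \label{SB.rational}
Let $K := k(a_1, b_1, \ldots, a_m, b_m)$ be a rational function field and put $D := \bigotimes_i [a_i,b_i)$. The function field of the Severi--Brauer variety $\SB(D)$ is purely transcendental over $k$.
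\end{lem}

\begin{proof}
Let $z_i$, $x_i$ be the generators of the $i$th factor. The subalgebra $L := K[x_1, \ldots, x_m]$ has as a basis the monomials $x^J := \prod_{i \in J} x_i$ for $J \subseteq \{1, \ldots, m\}$. The commutator with $z_i$ is the derivation $\theta_i$ of $L$ that fixes $x^J$ if $i \in J$ and kills it otherwise. Note that $\theta_i^2 = \theta_i$.

View $\SB(D)$ as the variety of left ideals of codimension $N$ in $D$, and let $\Omega$ be the open subscheme of those complementary to $L$. For a commutative $K$-algebra $R$, a point of $\Omega(R)$ is a left $D_R$-module structure on $L_R$ that extends the multiplication of $L_R$. In such a structure $z_i$ acts as $\theta_i + g_i$, where $g_i := z_i \cdot 1 \in L_R$. The remaining relations of $D$ say that
\begin{equation} \label{flat}
\theta_i(g_j) = \theta_j(g_i) \quad \text{and} \quad g_i^2 + g_i + \theta_i(g_i) = a_i \quad \text{for all $i$, $j$.}
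\end{equation}
Compare coefficients of $x^J$. The first set of equations holds if and only if
\[
g_i = c_i + \sum\nolimits_{J \ni i} f_J x^J,
\]
for uniquely determined elements $c_i \in R$ and $f_J \in R$, $J \ne \emptyset$. The second set then reads
\begin{equation} \label{param}
a_i = c_i^2 + c_i + \sum\nolimits_{J \ni i} f_J^2 \prod\nolimits_{j \in J} b_j.
\end{equation}
Regard the $b_i$, $c_i$, and $f_J$ as indeterminates. The right sides of \eqref{param} are then algebraically independent over $k(b_1, \ldots, b_m)$. So the coordinate ring of $\Omega$ is a nonzero localization of the polynomial ring over $k$ in these indeterminates.
\end{proof}

\begin{proof}[Proof of Theorem \ref{char2}]
By the no-name lemma it is enough to treat one generically free representation. The vector representation and a spin or half-spin representation embed $\Spin_n$ in $\GL_n \times \GL_N$, which is open in the representation $M_n \oplus M_N$. Consider the maps
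\[
(\GL_n \times \GL_N)/\Spin_n \to (\GL_n \times \PGL_N)/\SO_n \to (\GL_n \times \PP^{N-1})/\SO_n \to Q,
\]
where $Q := \GL_n/\SO_n$. The first two are torsors under $\Gm$ and $\Ga^{N-1} \rtimes \GL_{N-1}$, so they give purely transcendental extensions of function fields. The generic fiber of the third is $\SB(C)$. Here $C$ is the even Clifford algebra of the generic $n$-dimensional form $q$ over $k(Q)$ if $n$ is odd, and one of its two simple factors if $n$ is even. By Lemma \ref{SB.rational}, it remains to exhibit $k(Q)$ as a purely transcendental extension of $K$ with $C \cong D_{k(Q)}$. For the formulas on Clifford algebras used below, see \cite[Ch.~II]{EKM}.

Let $K_0$ be the field generated by the coefficients of $q$. Split off the plane spanned by the first two basis vectors, and repeat. This is a unique block unitriangular change of basis, after which $q$ is the orthogonal sum of binary forms
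\[
\alpha_i X^2 + \beta_i XY + \gamma_i Y^2 \ \cong\ \alpha_i (X^2 + XY + a_i Y^2), \qquad a_i := \alpha_i \gamma_i/\beta_i^2,
\]
and, if $n$ is odd, one form $\qform{\delta}$. The $\alpha_i$, $\beta_i$, $a_i$, the entries of the change of basis, and $\delta$ (if present) are algebraically independent generators of $K_0$ over $k$.

If $n = 2m+1$, number the planes from 1 to $m$. The field $k(Q)$ is obtained from $K_0$ by adjoining a square root of the half-discriminant, so it is $K_0(\sqrt{\delta})$. Over it, $C \cong \bigotimes_i [a_i, \delta\alpha_i) \cong \bigotimes_i [a_i, \alpha_i)$. Take $b_i := \alpha_i$.

If $n = 2m+2$, number the planes from 0 to $m$. Now $k(Q) = K_0(c)$, where $c^2 + c$ equals the Arf invariant $a_0 + \cdots + a_m$, so $c$ can replace $a_0$ in our list of generators. The Brauer class of $C$ is
\[
\sum\nolimits_{i=0}^m [a_i,\alpha_i) = \sum\nolimits_{i=1}^m [a_i, \alpha_0 \alpha_i),
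\]
and $C$ has degree $N$. Take $b_i := \alpha_0 \alpha_i$.
\end{proof}

\section{Cohomological invariants: Proof of Theorem \ref{detect}} \label{inv.sec}

In this section $k$ is algebraically closed and $\car k \ne p$. An \emph{invariant} of $G$ of degree $d$ is a natural transformation $H^1(-,G) \to H^d(-,\Z/p)$ on fields containing $k$. We use two facts from Part I of \cite{GMS}.
\begin{itemize}
\item A class in $H^d(k(\Aff^r),\Z/p)$ whose residue along every irreducible hypersurface of $\Aff^r$ is zero comes from $k$ (ibid., \S10). So it is zero if $d > 0$.
\item If an invariant vanishes on the generic fiber of a torsor over a regular local ring, then it vanishes on the closed fiber (ibid., \S12).
\end{itemize}

We first treat a class of finite groups that includes the extraspecial groups. The induction on centralizers in the proof follows \cite{Bo}.

\begin{thm} \label{finite}
Let $H$ be a finite $p$-group whose Frattini subgroup has order at most $p$, and let $V$ be a faithful representation of $H$.
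\begin{enumerate}
\item \label{finite.lift} For every prime $\ell$, the group $H$ has the $\ell$-lifting property, and $V/H$ is $\ell$-retract rational.
\item \label{finite.det} An invariant of $H$ that restricts to zero on every abelian subgroup is zero.
\end{enumerate}
\end{thm}

\begin{proof}
\eqref{finite.lift}: By Lemma \ref{lift.retract}, only the lifting property needs proof. An $H$-torsor is split by an extension of $p$-power degree, so we may take $\ell = p$. If $H$ is elementary abelian, every torsor is liftable by Kummer theory. Otherwise $H$ is a central extension of an elementary abelian group $\Gamma$ by $\mu_p$. For a suitable basis $\chi_1, \chi_2, \ldots$ of $H^1(\Gamma,\Z/p)$, the class of the extension is $\sum_{i=1}^m \chi_{2i-1} \cup \chi_{2i}$ plus a Bockstein. Bocksteins of degree 1 classes vanish over fields containing $k$. So a $\Gamma$-torsor over a field is a list $a_1, b_1, \ldots, a_m, b_m, \ldots$ of classes modulo $p$th powers, and its coboundary vanishes if and only if $\bigotimes_{i \le m} (a_i,b_i)$ is split.

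Take the list attached to an $H$-torsor over $F$. If $m > 0$, let $E$ be given by Corollary \ref{frame.lift}; if $m = 0$, let $E = F$. Over any regular local ring with residue field $E$, the slots of a lifted frame, together with arbitrary lifts of the remaining entries, form a list whose coboundary vanishes over the fraction field. Apply Lemma \ref{central}.

\eqref{finite.det}: Let $\alpha$ be such an invariant, of degree $d$. We use induction on $|H| + d$. If $d = 0$, then the value of $\alpha$ can be computed over an algebraic closure, where every torsor is trivial. So let $d > 0$. The hypothesis on $H$ passes to subgroups, so $\alpha$ vanishes on every proper subgroup.

We claim that the residue $\partial\alpha(\xi)$ is zero for every field $F$ and every $H$-torsor $\xi$ over $F((t))$. As $k$ contains all $p$-power roots of unity, the maximal pro-$p$ quotient of $\Gal_{F((t))}$ is the product of that of $\Gal_F$ with $\Z_p$, naturally in $F$. So $\xi$ is given by a pair $(\rho,g)$, where $\rho \colon \Gal_F \to H$ is a homomorphism and $g \in H$ centralizes its image. If $g$ is not central, then $\xi$ comes from a proper subgroup and $\alpha(\xi) = 0$. For a fixed central $g$, the rule
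\[
\rho \mapsto \partial\alpha(\rho,g) \in H^{d-1}(F,\Z/p)
\]
is an invariant of $H$ of degree $d-1$. It vanishes on every abelian subgroup $A$, because $A$ and $g$ generate an abelian group. By induction it is zero, proving the claim.

Now let $\xi$ be an $H$-torsor over a field $F$, which we may assume is finitely generated over $k$. By \eqref{finite.lift}, $\xi_E$ is liftable for some prime-to-$p$ extension $E$. Write $E$ as the residue field of a point of $\Aff^r$, and lift $\xi_E$ to a torsor $\eta$ over the local ring at that point. The completion of $k(\Aff^r)$ along a hypersurface is $k$-isomorphic to a field of Laurent series. So the claim and the first fact above give $\alpha(\eta_{k(\Aff^r)}) = 0$, and the second fact gives $\alpha(\xi_E) = 0$. Since $[E:F]$ is prime to $p$, we conclude that $\alpha(\xi) = 0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{detect}]
Define $\SO_n$ by the form $\qform{1, \ldots, 1}$. Its diagonal subgroup $\Gamma$ is the group of vectors of even weight in $\F_2^n$. As in \cite{BRV}, we work with the inverse image $H$ of $\Gamma$ in $\Spin_n$. Its Frattini subgroup lies in $\mu_2$.

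The map $H^1(F,H) \to H^1(F,\Spin_n)$ is onto for every field $F$. Indeed, diagonalizing the form attached to a $\Spin_n$-torsor gives a $\Gamma$-torsor with trivial coboundary. It lifts to an $H$-torsor, which induces the given torsor after we adjust it by an element of $H^1(F,\mu_2)$. So an invariant of $\Spin_n$ is determined by its restriction to $H$, and Theorem \ref{finite}\eqref{finite.det} gives the first assertion.

Two elements of $H$ commute if and only if their images in $\F_2^n$ are orthogonal for the dot product. So the image of an abelian subgroup $A$ of $H$ has dimension at most $\lfloor n/2 \rfloor$, and $A$ is a product of $r \le \lfloor n/2 \rfloor + 1$ cyclic groups. By Kummer theory, every $A$-torsor is defined over a field of transcendence degree at most $r$ over $k$. Such a field has cohomological dimension at most $r$. Hence every invariant of $\Spin_n$ of degree greater than $\lfloor n/2 \rfloor + 1$ vanishes on all these subgroups $A$, and is zero.
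\end{proof}

\section{Pfister numbers: Proof of Theorem \ref{pfister}} \label{pfister.sec}

For quadratic forms, the chain lemma takes the following shape. By a \emph{rescaling} of a diagonal form $q$ we mean the following operation: choose a set $J$ of an even number of entries and a nonzero value $\nu$ of the form $\qform{1, -\disc q_J}$, and multiply the entries in $J$ by $\nu$.

\begin{prop} \label{rescale}
Suppose $\car F \ne 2$, and let $q$ be a diagonal form of dimension $2m+2$ over $F$ with trivial discriminant and Clifford invariant. Over some extension of odd degree, at most $3 \cdot 2^m$ rescalings, each with $|J| \le 2m$, transform $q$ into a hyperbolic form.
\end{prop}

\begin{proof}
We may assume $m \ge 1$. Take the frame of Example \ref{clifford}. The sets $e_i := \{2i-1, 2i\}$ for $i \le m$ are independent and pairwise orthogonal in $W$, so they extend to a symplectic basis. Apply Theorem \ref{chain.frame} with this basis.

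At the start, $x_J^2 = \disc q_J$ modulo squares for all $J \in W$. Accompany each move $(J,u)$ by the rescaling of $q_J$ by the norm of $u$. By \eqref{power} these equalities persist, and $\disc q$ does not change. At the end, each $q_{e_i}$ has trivial discriminant, so it is a hyperbolic plane. The last two entries also form a hyperbolic plane, because $\disc q$ is trivial.
\end{proof}

\begin{proof}[Proof of Theorem \ref{pfister}]
Write $n = 2m+2$. A rescaling subtracts $\qform{1,-\nu} \ot q_J$ from the Witt class of $q$. In the Witt ring we have
\[
\lambda \qform{1,-d} + \lambda' \qform{1,-d'} = \qform{\lambda,\lambda'} \ot \qform{1,-d} + \lambda' d \qform{1,-dd'}.
\]
Applying this repeatedly writes $q_J$ as the sum of $|J|/2 - 1$ forms similar to 2-fold Pfister forms and one form similar to $\qform{1,-\disc q_J}$. The product of the last form with $\qform{1,-\nu}$ is hyperbolic by the choice of $\nu$. So each rescaling in Proposition \ref{rescale} contributes fewer than $m$ forms similar to 3-fold Pfister forms. The total is at most $3m2^m \le n2^{n/2}$.
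\end{proof}

\section{The Merkurjev--Suslin theorem} \label{MS.sec}

We close with a new proof of injectivity in the main theorem of \cite{MS}. The original proof goes through Quillen's computation of the $K$-theory of Severi--Brauer varieties and Hilbert's Theorem 90 for $K_2$. Here we need only Theorem \ref{chain} and the transfer for $K_2$ with its projection formula, see \cite[Ch.~7]{GS}.

\begin{cor}[Merkurjev--Suslin]
If $F$ contains a primitive $p$th root of unity, then the homomorphism $K_2(F)/p \to \Br(F)$ that sends $\{a,b\}$ to the class of $(a,b)$ is injective.
\end{cor}

\begin{proof}
Since $\{\nu,\nu\} = \{\nu,-1\}$, a move changes $\sum_i \{a_i,b_i\}$ by
\[
\sum\nolimits_i \bigl( s_i \{a_i,\nu\} + r_i \{\nu,b_i\} + r_i s_i \{\nu,-1\} \bigr) = \{\nu,\alpha\},
\]
with $\alpha$ as in \eqref{alpha}. As $\nu$ is a norm from $F[T]/(T^p - \alpha)$, the projection formula shows that $\{\nu,\alpha\}$ is divisible by $p$. By Theorem \ref{chain}, an element of the kernel therefore vanishes in $K_2(E)/p$ for some prime-to-$p$ extension $E$. Applying the transfer, it vanishes in $K_2(F)/p$.
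\end{proof}

\begin{ques*}
Does Theorem \ref{chain} hold without extending $F$, if any finite number of moves is allowed?
\end{ques*}

By the argument of \S\ref{spin.sec}, a positive answer for $p = 2$ would make $V/\Spin_n$ retract rational for all $n$.

\end{document}
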